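\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tan}{Tan}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\sC{{\mathscr C}}
\def\sX{{\mathscr X}}
\def\vep{\varepsilon}

\title[Entropy expansiveness of singular flows]{Singular flows away from homoclinic tangencies are entropy expansive}
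\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $C^1$ vector field away from homoclinic tangencies is entropy expansive, at a scale that is uniform in a $C^1$ neighborhood. Nothing is assumed about the singularities, which may be degenerate and need not be isolated.

It follows that the metric entropy is upper semi-continuous in the measure and the vector field. This removes both the error term and the hyperbolicity assumption from a theorem of Shi, Yang and Yang, and proves their conjecture on star flows without any genericity assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Singular flows}
Let $M$ be a compact Riemannian manifold of dimension $d$ without boundary, and let $\sX^1(M)$ be the space of $C^1$ vector fields on $M$. We write $\phi_t$ for the flow of a vector field $X$, and $\Sing(X)$ for its set of zeros.

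The hyperbolicity of a flow is expressed through its linear Poincar\'e flow $\psi_t$. In the theory of Liao (see~\cite{GY}), $\psi_t$ approximates the true dynamics at distances from an orbit that are small compared with the speed of that orbit. Entropy, however, is measured at a fixed scale. When regular orbits accumulate on $\Sing(X)$ the two scales come apart, and the methods developed for diffeomorphisms no longer apply.

\subsection{Entropy theory for flows}
Following Bowen~\cite{B72}, we call a vector field \emph{$\vep$-entropy expansive} if each set
$$B_\infty(z,\vep)=\{x:\ d(\phi_k(x),\phi_k(z))\le\vep\text{ for all }k\in\ZZ\},\qquad z\in M,$$
has zero topological entropy for $\phi_1$. Let $\cT$ be the set of vector fields having a hyperbolic periodic orbit whose stable and unstable manifolds meet non-transversely. Vector fields outside $\Cl(\cT)$ are said to be \emph{away from homoclinic tangencies}.

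Liao, Viana and Yang~\cite{LVY} proved that diffeomorphisms away from tangencies are entropy expansive. For singular flows, Pacifico, Yang and Yang obtained entropy expansiveness of sectional hyperbolic sets~\cite{PYY1}, and almost expansiveness of an open and dense set of star flows~\cite{PYY2}. Both properties make the entropy upper semi-continuous. Liao, Tao, Tong and Yang~\cite{LTTY} studied certain $C^{1+\alpha}$ attractors away from tangencies, and proved upper semi-continuity of a partial entropy among measures giving no weight to the singularities.

For general flows away from tangencies, the best result known to us is due to Shi, Yang and Yang~\cite[Section 1.5]{SYY}. If $X\notin\Cl(\cT)$ has only hyperbolic singularities, $X_n\to X$, and $\mu_n\to\mu$ are invariant measures, they show that
\begin{equation}\label{e.SYY}
\limsup_{n\to\infty} h_{\mu_n}(X_n)\le h_\mu(X)+L_2\,\mu(\Sing(X))
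\end{equation}
for some $L_2>0$. They suggest that the last term may reflect a real loss of entropy at singularities, and conjecture that no loss occurs for (generic) star flows.

\subsection{Statement of results: entropy expansiveness}
We show that the theorem of~\cite{LVY} holds for flows with no additional hypothesis.

\begin{main}\label{m.A}
For every $X\in\sX^1(M)\setminus\Cl(\cT)$ there are $\vep>0$ and a $C^1$ neighborhood $\cU$ of $X$ such that every $Y\in\cU$ is $\vep$-entropy expansive.
\end{main}

This will follow from a criterion that does not mention tangencies. The \emph{center} of a singularity $\sigma$ is the sum of the generalized eigenspaces of $DX(\sigma)$ for the eigenvalues with zero real part.

\begin{definition}
An invariant set of regular points is \emph{$\tau$-dominated of index $i$}, where $1\le i\le d-2$, if its normal bundle has a $\psi_t$-invariant splitting $E\oplus F$ with $\dim E=i$ and
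$$\|\psi_t|E_x\|\cdot\|\psi_{-t}|F_{\phi_t(x)}\|\le 1/2\qquad\text{for all $x$ and all }t\ge\tau .$$
An ergodic measure is \emph{$\tau$-adapted} if the regular part of its support has such a splitting, with Lyapunov exponents $\le0$ along $E$ and $\ge0$ along $F$.
\end{definition}

\begin{main}\label{m.B}
Suppose that the center of every singularity of $X\in\sX^1(M)$ has dimension at most two. For every $\tau>0$ there are $\vep>0$ and a $C^1$ neighborhood $\cU$ of $X$ with the following property. If $Y\in\cU$, and all ergodic measures of $Y$ with positive entropy are $\tau$-adapted, then $Y$ is $\vep$-entropy expansive.
\end{main}

The proof uses neither countable partitions nor fake foliations. We first show that entropy inside a set $B_\infty(z,\vep)$ produces two orbits that always stay close, and whose displacement points along $F$ at one time and along $E$ at a later time. We then prove that this cannot happen. Away from singularities, this is just the invariance of a cone field. Near singularities, a displacement along $F$ may turn into a long time lag between the two orbits, and most of the work goes into showing that this lag cannot turn into a displacement along $E$. For non-isolated singularities this requires an argument of Poincar\'e--Bendixson type.

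\subsection{Applications: upper semi-continuity, and star flows}
The last term in~\eqref{e.SYY} can be deleted, whatever the singularities are.

\begin{maincor}\label{m.C}
Let $X\in\sX^1(M)\setminus\Cl(\cT)$ and $X_n\to X$ in the $C^1$ topology. If $\mu_n$ is an invariant probability measure of $X_n$ and $\mu_n\to\mu$ in the weak* topology, then
$$\limsup_{n\to\infty} h_{\mu_n}(X_n)\le h_\mu(X).$$
Moreover, every continuous potential has an equilibrium state for $X$, and the topological entropy is upper semi-continuous at $X$.
\end{maincor}

A \emph{star} vector field is an interior point of the set of vector fields whose singularities and periodic orbits are all hyperbolic. The next statement proves~\cite[Conjecture 1]{SYY} for all of them. For an open and dense subset, the conjecture follows from~\cite{PYY2}.

\begin{maincor}\label{m.D}
The conclusions of Theorem~\ref{m.A} and Corollary~\ref{m.C} hold for every star vector field.
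\end{maincor}

\subsection{Structure of the paper}
Section~\ref{s.2} fixes the notation and shows that Theorem~\ref{m.B} applies away from tangencies, with one standard proof left to the appendix. The pair of orbits is constructed in Section~\ref{s.3}. In Section~\ref{s.4} we study orbits near the singular set and treat pairs with no time lag. In Section~\ref{s.5} we choose the places, called gates, where the lag is measured, and Section~\ref{s.6} compares two consecutive gates. The main results are proved in Section~\ref{s.7}.

\section{Preliminaries}\label{s.2}

\subsection{Notation}
We embed $M$ isometrically in some $\RR^N$ and measure distances in $\RR^N$. Linear maps on $T_xM$ are extended to $\RR^N$ by first projecting orthogonally. For a vector field $Y$ we write $x_t=\phi_t(x)$, $\dot x_t=Y(x_t)$, $x_I=\{x_t:t\in I\}$ and $\Phi_t=D\phi_t$.

At a regular point $x$, let $\pi$ be the orthogonal projection onto $\cN_x=T_xM\cap Y(x)^\perp$. The linear Poincar\'e flow is $\psi_t=\pi\circ\Phi_t$, and it satisfies $\psi_t=\psi_t\circ\pi$. On a $\tau$-dominated set, the angle between $E$ and $F$ is bounded below in terms of $\tau$ and the $C^1$ norm of $Y$. We put $\hat E=E\oplus\RR Y$ and $\hat F=F\oplus\RR Y$. If $\pi v=v^E+v^F\ne0$, the \emph{slope} of $v$ is $|v^F|/|v^E|\in[0,\infty]$. For $t\ge\tau$, the map $\psi_t$ at least doubles slopes.

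For $\sigma\in\Sing(X)$ let $A_\sigma=DX(\sigma)$, and let $\chi_1(\sigma)\le\dots\le\chi_d(\sigma)$ be the real parts of its eigenvalues. When $\chi_k<\chi_{k+1}$ we write $T_\sigma M=P_k\oplus Q_k$ for the spectral splitting in which $P_k$ corresponds to $\chi_1,\dots,\chi_k$. For $v\ne0$, let $\chi^-(v)$ and $\chi^+(v)$ be the smallest and the largest real part for which $v$ has a non-zero spectral component. Thus $\frac1t\log|e^{tA_\sigma}v|\to\chi^\pm(v)$ as $t\to\pm\infty$.

\subsection{Sequences, and the normal displacement}\label{ss.seq}
We will work with a sequence of vector fields $Y_n\to X$ and with sequences of orbits and times. The index $n$ is suppressed, so that $Y$ means $Y_n$. The symbols $\to$, $o(\cdot)$, $O(\cdot)$, $\lesssim$ and the word ``bounded'' refer to $n\to\infty$. ``Bounded below'' means bounded below by a positive constant, and ``fixed'' means independent of $n$.

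We pass to subsequences freely, so that numbers converge in $[-\infty,\infty]$, and points, subspaces and compact sets converge. For $v\ne0$ we write
$$[v]=\lim v/|v|.$$
An estimate proved for every sequence of times in a sequence of intervals holds uniformly on those intervals.

Since $Y\to X$ in the $C^1$ topology, for $|z'-z|\to0$ and bounded $t$ we have
\begin{equation}\label{e.lin}
z'_t-z_t=\Phi_t(z'-z)+o(|z'-z|),
\end{equation}
where $\Phi_t$ may be evaluated at any point at distance $o(1)$ from $z$. If moreover $z\to\sigma\in\Sing(X)$, then $\Phi_t-e^{tA_\sigma}\to0$ and
\begin{equation}\label{e.field}
Y(z')-Y(z)=A_\sigma(z'-z)+o(|z'-z|).
\end{equation}

For regular points we write $z'\approx z$ if $|z'-z|=o(|Y(z)|)$. This implies $Y(z')=Y(z)+o(|Y(z)|)$. It is an equivalence relation, and the flow preserves it for bounded times.

There is $\beta>0$, depending only on a bound for the $C^1$ norm of $Y$, with the following property. If $|y-x|\le\beta|Y(x)|$ and $x$ is regular, then $s\mapsto\langle y_s-x,Y(x)\rangle$ has derivative at least $|Y(x)|^2/2$ on $[-2\beta,2\beta]$. It therefore has a unique zero $s$ there, and $|s|\le2|y-x|/|Y(x)|$. We call
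$$\nu(x,y)=y_s-x$$
the \emph{normal displacement}. It is non-zero if the two orbits are distinct. When the orbit of $x$ is $\tau$-dominated, we denote the slope of $\nu(x,y)$ by $r(x,y)$. The following is a form of Liao's estimates; compare~\cite[Section 2]{GY}.

\begin{lemma}\label{l.nu}
If $y\approx x$ and $t$ is bounded, then
$$\nu(x,y)=\pi(y-x)+o(|y-x|),\qquad \nu(x_t,y_t)=\psi_t\nu(x,y)+o(|\nu(x,y)|).$$
\end{lemma}

\begin{proof}
The first formula follows from $y_s-y=sY(x)+o(|y-x|)$. For the second, replace $y$ by $y_s$, which changes neither displacement. Then apply the first formula to $(x_t,y_t)$ and use~\eqref{e.lin}.
\end{proof}

\subsection{Flows away from tangencies}
The next lemma is a flow version of~\cite[Proposition 3.4]{LVY}; see also~\cite[Lemma 7.3]{SYY}. We give the proof in the appendix, to make clear that it needs no assumption on the singularities.

\begin{lemma}\label{l.adapted}
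If $X\notin\Cl(\cT)$, there is $\tau>0$ such that, for all $Y$ near $X$, every ergodic measure of $Y$ with positive entropy is $\tau$-adapted.
\end{lemma}

\begin{lemma}\label{l.center}
If $X\notin\Cl(\cT)$, the center of every singularity has dimension at most two.
\end{lemma}

\begin{proof}
Suppose that the center of $\sigma$ has dimension at least three. After a $C^1$ small perturbation, $X$ is linear in a chart at $\sigma$. By perturbing the diagonal blocks of a real block triangular form, we arrange that the eigenvalues on the imaginary axis are simple, and are either $0,\pm\omega\sqrt{-1}$, or $\pm\omega\sqrt{-1},\pm\omega'\sqrt{-1}$ with $\omega'/\omega$ rational.

The flow on the center is now periodic. So the center contains an open set $D\times S^1$, where $D$ is a disk of dimension two or three, on which the flow rotates the second factor. Add a small multiple of a compactly supported vector field on $D$ having a hyperbolic zero with a homoclinic orbit. Extend this perturbation so that, near the center, it does not depend on the remaining coordinates. We get a hyperbolic periodic orbit whose stable and unstable manifolds share a two-dimensional cylinder. A transverse intersection would be one-dimensional, so $X\in\Cl(\cT)$.
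\end{proof}

\section{Construction of a pair of orbits}\label{s.3}

In this section $Y$ is a single vector field. The idea of finding pairs of orbits in a relative product over a Pinsker factor comes from topological dynamics; see Blanchard, Host and Ruette~\cite{BHR}.

\begin{proposition}\label{p.pair}
Suppose that all ergodic measures of $Y$ with positive entropy are $\tau$-adapted, and that $Y$ is not $\vep$-entropy expansive. Let $\cG\subset M$ be a Borel set and $0<\kappa<\beta$. Then there are times $a<b$ and points $x,y$ on distinct orbits, both $\tau$-dominated of the same index, such that:
\begin{enumerate}[label={(\Roman*).}]
\item $|x_k-y_k|\le2\vep$ for all $k\in\ZZ$;
\item $|y_t-x_t|<\kappa|\dot x_t|$ for $t=a$ and $t=b$;
\item $r(x_a,y_a)>1/\kappa$ and $r(x_b,y_b)<\kappa$;
\item either $x_a,x_b\in\cG$, or the orbit of $x$ does not meet $\cG$.
\end{enumerate}
\end{proposition}

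\begin{proof}
\emph{Step 1: a relative product.} Let $f=\phi_1$. The set $\{(z,x):x\in B_\infty(z,\vep)\}$ is compact and $f\times f$-invariant. Its first projection is a factor map, with a fiber of positive entropy. The conditional variational principle~\cite{DS} says that the supremum of the topological entropies of the fibers of a factor map equals the supremum of the relative entropies of invariant measures. Hence some ergodic measure on this set has relative entropy $h>0$ over the first coordinate.

Let $(\Omega,\PP,\vartheta)$ be its relative Pinsker factor, that is, the largest factor that extends the first coordinate with zero relative entropy. The measure can be written as $\mathbf m=\int\delta_\omega\times\mu_\omega\,d\PP$ on $\Omega\times M$, with $f_*\mu_\omega=\mu_{\vartheta\omega}$. Its entropy relative to $\Omega$ is still $h$. Each set $\Lambda_\omega=\supp\mu_\omega$ is contained in some $B_\infty(z,\vep)$. The measure
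$$\mathbf m_2=\int\delta_\omega\times\mu_\omega\times\mu_\omega\,d\PP$$
is ergodic. Indeed, otherwise the Furstenberg--Zimmer theorem (see~\cite{Gl}) would give a non-trivial intermediate isometric extension of $\Omega$, and such an extension has zero relative entropy.

The measure $\mu=\int\mu_\omega\,d\PP$ is $f$-ergodic and has entropy at least $h$. So $\mu$-almost every point is regular and non-periodic, and $\int_0^1(\phi_t)_*\mu\,dt$ is $\tau$-adapted. The flow direction has exponent zero. Therefore the exponents of $\Phi_t$ are $\le0$ on $\hat E$ and $\ge0$ on $\hat F$.

For $\mathbf m_2$-almost every $(\omega,x,y)$, the points $x$ and $y$ lie on distinct orbits. Otherwise, by ergodicity, $y=x_s$ almost surely for one constant $s$. Then almost every $\mu_\omega$ would be a Dirac mass, and $h=0$.

\emph{Step 2: tangent directions of $\Lambda_\omega$.} Let $\Tan(\omega,x)$ be the set of limits of $(y-x)/|y-x|$ as $y\to x$ in $\Lambda_\omega\setminus\{x\}$. Up to normalization, this family is invariant under $\Phi_1$.

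We follow Ruelle's argument~\cite{Ru}. Let $\sC_\rho$ be the partition of $M$ by a grid of cubes of side $\rho$, and let $k\in\ZZ$. Put
$$L_\rho(\omega,x)=\sup\big\{|y_k-x_k|/|y-x|:\ y\in\Lambda_\omega,\ 0<|y-x|\le\sqrt N\rho\big\},$$
with $\sup\emptyset=0$. The set $f^k(\Lambda_\omega\cap\sC_\rho(x))$ meets at most $c_N(1+L_\rho(\omega,x))^N$ cubes, where $c_N$ depends only on $N$. The entropy of $\sC_\rho$ under $f^k$, relative to $\Omega$, is at most $\int H_{\mu_\omega}(f^{-k}\sC_\rho\mid\sC_\rho)\,d\PP$. Letting $\rho\to0$, dominated convergence gives
$$|k|\,h\le\log c_N+N\int\log\Big(1+\sup_{v\in\Tan(\omega,x)}|\Phi_kv|\Big)\,d\mathbf m .$$
If $\Tan\subset\hat E$ almost everywhere, we divide by $k$ and let $k\to+\infty$ to get $h=0$. So, by ergodicity, $\Tan\not\subset\hat E$ almost everywhere.

Let $R(\omega,x)$ be the supremum of the slopes of the vectors of $\Tan(\omega,x)\setminus\RR Y(x)$. It is positive almost everywhere, and it at least doubles after $k\ge\tau$ iterates. By Poincar\'e recurrence, $R=\infty$ almost everywhere. In the same way, letting $k\to-\infty$, we find that almost every $\Tan(\omega,x)$ contains vectors of arbitrarily small slope.

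\emph{Step 3: choice of the pair.} Let $B=\phi_{[-1,0]}(\cG)$ if this set has positive $\mu$-measure. Otherwise let $B$ be the set of points whose orbit avoids $\cG$, which then has full measure. Let $W^F$ be the set of $(\omega,x,y)$ with $x\in B$ such that
$$|y_t-x_t|<\kappa|\dot x_t|\quad\text{and}\quad r(x_t,y_t)>1/\kappa\qquad\text{for all }t\in[0,1].$$
Define $W^E$ likewise, with $r(x_t,y_t)<\kappa$. These conditions are open in $y$. By Step~2 and Lemma~\ref{l.nu}, for almost every $(\omega,x)$ with $x\in B$, each of them holds at some $y\in\Lambda_\omega$. Hence both sets have positive $\mathbf m_2$-measure. By ergodicity, almost every point of $W^F$ enters $W^E$ at some time $k\ge2$. We take such a point, and choose $a\in[0,1]$ and $b\in[k,k+1]$ so that (IV) holds.
\end{proof}

\section{Local dynamics near the singular set}\label{s.4}

In Sections~\ref{s.4} to~\ref{s.6} we use the conventions of Section~\ref{ss.seq}, in the following setting. The vector field $X$ is as in Theorem~\ref{m.B}, $Y\to X$, and $\tau$ and $i$ are fixed. The points $x,y$ lie on distinct orbits of $Y$, both $\tau$-dominated of index $i$, and
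\begin{equation}\label{e.close}
\sup_{t\in\RR}|x_t-y_t|\le\vep\to0 .
\end{equation}
The letters $z,z'$ stand for arbitrary regular points of $Y$. The word ``singularity'' always refers to $X$. Every statement has a \emph{reversed} form, obtained by changing the signs of $X$ and $Y$.

\subsection{Cones}
An interval $I$, or the arc $z_I$, is \emph{slow} if $\sup_I|\dot z_t|\to0$. A slow arc converges to a connected subset of $\Sing(X)$. By~\eqref{e.close}, $x$ and $y$ have the same slow intervals. A \emph{chord} on $I$ is a non-zero difference $z'_t-z_t$ that tends to zero uniformly on $I$.

Let $K\subset\Sing(X)$ be compact, with $\chi_k<\chi_{k+1}$ on $K$, and put $P=P_k$, $Q=Q_k$. This splitting is continuous on $K$. We extend the projections $v\mapsto v^P$ and $v\mapsto v^Q$ continuously to a neighborhood of $K$.

\begin{lemma}\label{l.cone}
Suppose that $z_{[a,b]}$ converges to a subset of $K$. Let $v_t$ be either $\dot z_t$ or a chord $z'_t-z_t$ on $[a,b]$, and let $a\le t\le t'\le b$.
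\begin{enumerate}
\item If $[v_t]\in Q$, then $[v_{t'}]\in Q$. If $[v_t]\notin P$, then $[v_{t'}]\notin P$, and even $[v_{t'}]\in Q$ when $t'-t\to\infty$.
\item If $\chi_k<0$ on $K$ and $[v_b]\notin Q$, then $|v_{t'}|\lesssim e^{-\lambda(t'-t)}|v_t|$ for some fixed $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness there is $T>0$ with $\|e^{TA}|P\|\,\|e^{-TA}|Q\|\le1/4$ on $K$. In case (2) we also require $\|e^{TA}|P\|\le1/4$. Put $\varrho_t=|v_t^Q|/|v_t^P|$. By~\eqref{e.lin}, for each fixed $\theta>0$ and large $n$, $\varrho_t\ge\theta$ implies $\varrho_{t+T}\ge2\theta$. Over a bounded time, limit directions move by the linear flow, which preserves $P$ and $Q$. This proves (1).

In case (2), $\varrho_b$ is bounded. So for each fixed $\theta$ we have $\varrho_t\le\theta$ outside a final interval of bounded length. If $\theta$ is small, this inequality implies $|v_{t+T}|\le|v_t|/2$.
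\end{proof}

We will often use (1) in its contrapositive form, to go back from $t'$ to $t$.

\begin{lemma}\label{l.rigid}
Suppose that $\chi_k<0$ on $K$, that $[a,b]$ is slow for $z$ and $z'$, and that $z_{[a,b]}$ converges to a subset of $K$. Put $w_t=z'_t-z_t$. If $w_b\to0$ and $[w_b]\notin Q$, then $w$ is a chord on $[a,b]$, and
$$|w_t|\lesssim|(\dot z'_t-\dot z_t)^P|\qquad\text{on }[a,b].$$
In particular, $z'_t\approx z_t$ whenever $[\dot z_t]$ and $[\dot z'_t]$ lie in $Q$.
\end{lemma}

\begin{proof}
Choose $\delta\to0$ so that $|w_b|$ and the speeds of both arcs are $o(\delta)$. Let $[a',b]$ be the largest final subinterval on which $|w_t|\le\delta$. There $w$ is a chord, so $|w_t|\lesssim|w_t^P|$ by Lemma~\ref{l.cone}(1). Since $A|P$ is invertible, \eqref{e.field} gives the stated inequality on $[a',b]$. Hence $|w_{a'}|=o(\delta)$, and so $a'=a$. The last assertion follows because $|\dot z'_t|\le|\dot z_t|+O(|w_t|)$.
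\end{proof}

\begin{lemma}\label{l.land}
Let $z_{[a,b]}$ be slow and $z_b\to\sigma$. If $[\dot z_b]$ has a non-zero component in the stable space of $A_\sigma$, then the length of $z_{[a,b]}$ tends to zero.
\end{lemma}

\begin{proof}
If the stable space has dimension $k$, the inequalities $\chi_k<0$ and $\chi_k<\chi_{k+1}$ hold at all singularities in a fixed closed ball around $\sigma$ (take $Q=0$ if $k=d$). Let $z_{[a',b]}$ be the largest final subarc in this ball. By Lemma~\ref{l.cone}(2), its length is $O(|\dot z_{a'}|)=o(1)$. So $a'=a$.
\end{proof}

\subsection{Limits of the dominated splitting}
Suppose that $x_t\to\sigma\in\Sing(X)$, and put $A=A_\sigma$ and $p=[\dot x_t]$. We keep the names $E,F,\hat E,\hat F$ for the limits of these spaces at $x_t$. Then $\hat E+\hat F=T_\sigma M$ and $\hat E\cap\hat F=\RR p$. In the limit, $\psi_uv$ is the component of $e^{uA}v$ orthogonal to $e^{uA}p$, and $E\oplus F$ is still dominated. This is the extended linear Poincar\'e flow of Li, Gan and Wen~\cite{LGW}, and the next lemma is a variant of their matching of splittings. It holds for $y$ as well as for $x$.

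\begin{lemma}\label{l.match}
\begin{enumerate}
\item If $\chi^+(p)>\chi_i$, then $\chi_i<\chi_{i+1}$ and $\hat E=P_i\oplus\RR p$. If moreover $p\in Q_i$, then $\hat F=Q_i$.
\item If $\chi^-(p)<\chi_{i+2}$, then $\chi_{i+1}<\chi_{i+2}$ and $\hat F=Q_{i+1}\oplus\RR p$. If moreover $p\in P_{i+1}$, then $\hat E=P_{i+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (2) is the reversed form of (1), so we prove (1). Let $P$ and $Q$ be the spectral subspaces for the real parts $\le\chi_i$ and $>\chi_i$. Put $\lambda(v)=\limsup_{u\to+\infty}\frac1u\log|\psi_uv|$.

The angle between $e^{uA}p$ and $P$ is bounded below for $u\ge0$, so $\lambda(v)=\chi^+(v)\le\chi_i$ for $v\in P\setminus\{0\}$. If $v\notin P\oplus\RR p$, then $v^Q\notin\RR p^Q$, and projecting to $Q$ shows that $\lambda(v)>\chi_i$. By domination, $\hat E=\{\lambda\le\lambda_0\}$ for some $\lambda_0$. If $\lambda_0<\chi_i$, this space has dimension at most $i$, which is false. So $\hat E\supset P\oplus\RR p$. Comparing dimensions, we get equality and $\dim P=i$.

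Now let $p\in Q$. As $u\to-\infty$, we have $|\psi_uv|=o(|\psi_ue|)$ for all $v\in Q$ and all non-zero $e\in E=\pi P$. The angle between $\psi_uE$ and $\psi_uF$ is bounded below, so $\pi v$ has no component along $E$. Thus $Q\subset\hat F$, and the dimensions agree.
\end{proof}

\subsection{Orbits with no time lag}
\begin{proposition}\label{p.nolag}
Let $b-a\to\infty$, and let $x_{[a,b]}$ be slow, with $\chi_i<0$ on its limit. Let $z$ be a point on the orbit of $y$ such that $z_t-x_t$ is a chord on $[a,b]$, $z_a\approx x_a$ and $z_b\approx x_b$. If $r(x_a,z_a)$ is bounded below, then $r(x_b,z_b)\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $r(x_b,z_b)$ is bounded. Write $\nu(x_a,z_a)=z_{a+s_a}-x_a$ and $\nu(x_b,z_b)=z_{b+s_b}-x_b$, with $s_a,s_b\to0$. Consider the chords
$$v_t=z_t-x_{t-s_a},\qquad w_t=z_t-x_{t-s_b}.$$
By~\eqref{e.lin}, $[v_a]=[\nu(x_a,z_a)]$ and $[w_b]=[\nu(x_b,z_b)]$.

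Choose $\theta\to0$ so slowly that $s_a$, $s_b$, and the relative errors in~\eqref{e.lin} for these chords over any fixed time, are all $o(\theta)$. Let $[a,a']$ be the largest initial subinterval on which $|\pi v_t|\ge\theta|v_t|$. Let $[b',b]$ be the largest final subinterval on which $|\pi w_t|\ge\theta|w_t|$. For $t\in[a,a']$ and bounded $u$,
$$\pi v_{t+u}=\psi_u\pi v_t+o(|\pi v_t|).$$
As in Lemma~\ref{l.cone}, it follows that the slope of $v_t$ is bounded below on $[a,a']$, and tends to $\infty$ when $t-a\to\infty$. Likewise, the slope of $w_t$ is bounded on $[b',b]$, and tends to $0$ when $b-t\to\infty$.

Suppose that the two intervals have a common point $t$. The vector $w_t-v_t=x_{t-s_a}-x_{t-s_b}$ is zero or makes an angle $O(|s_a|+|s_b|)$ with $\RR\dot x_t$. Hence
$$|\pi w_t-\pi v_t|=o(\theta)(|v_t|+|w_t|)=o(|\pi v_t|+|\pi w_t|).$$
So $[\pi v_t]=[\pi w_t]$. Since $t-a\to\infty$ or $b-t\to\infty$, this contradicts the estimates on the slopes.

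Therefore $a'<b'$, and the defining inequalities are equalities at $a'$ and $b'$. In bounded time, a normal vector keeps an angle bounded below with the flow. So $a'-a\to\infty$ and $b-b'\to\infty$.

Let $\sigma=\lim x_{a'}$, $p=[\dot x_{a'}]=\pm[v_{a'}]$ and $e=[\pi v_{a'}]\in F$. The ratio $|\pi v_t|/|v_t|$ attains its minimum on $[a,a']$ at $a'$. In the limit this gives $|\psi_ue|\ge|e^{uA_\sigma}p|$ for all $u\le0$. By domination, for each non-zero $e'\in E$, the ratio $|e^{uA_\sigma}e'|/|e^{uA_\sigma}p|$ grows exponentially as $u\to-\infty$. That is, $\chi^-(e')<\chi^-(p)$. As $\dim E=i$, we obtain
\begin{equation}\label{e.above}
\chi_i(\sigma)<\chi^-(p).
\end{equation}

Let $\sigma'=\lim x_{b'}$ and $q=[\dot x_{b'}]$. In the same way, the vector $e''=[\pi w_{b'}]\in E$ satisfies $|\psi_ue''|\ge|e^{uA_{\sigma'}}q|$ for all $u\ge0$. If $\chi^+(q)>\chi_i(\sigma')$, Lemma~\ref{l.match}(1) gives $e''\in P_i\oplus\RR q$, which contradicts this inequality. So $\chi^+(q)\le\chi_i(\sigma')<0$.

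By Lemma~\ref{l.land}, $x_{[a,b']}$ converges to $\sigma'$, and in particular $\sigma=\sigma'$. Apply Lemma~\ref{l.cone}(1) with $K=\{\sigma\}$ and with $P$ the spectral subspace for the real parts $\le\chi_i$. Since $q\in P$, we get $p\in P$. This contradicts~\eqref{e.above}.
\end{proof}

\section{Construction of the gates}\label{s.5}

If the singularities are not isolated, a slow arc can travel a long way along $\Sing(X)$, and the spectrum can change on the way. We will cut such arcs at singularities with one-dimensional center.

\subsection{Passages}
Let $\sigma$ be a singularity with one-dimensional center, so that the center is $\ker A_\sigma$. Fix an affine function $\xi=\xi_\sigma$ on $\RR^N$ with $\xi(\sigma)=0$, whose linear part vanishes on the stable and unstable spaces and has norm one on $\ker A_\sigma$. Singularities $\sigma'$ close to $\sigma$ have center of dimension at most one. Since $A_\sigma(\sigma'-\sigma)$ is small compared with $|\sigma'-\sigma|$, they satisfy
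\begin{equation}\label{e.xi}
|\sigma'-\sigma|\le2|\xi(\sigma')|.
\end{equation}
A time $t$ is a \emph{passage of $z$ through $\sigma$} if $z_t\to\sigma$, and $z_t$ is preceded and followed by slow arcs whose lengths are bounded below.

\begin{lemma}\label{l.pass}
\begin{enumerate}
\item For each fixed $\ell>0$ and every small fixed $\rho>0$ the following holds. If $|z_t-\sigma|\le\rho$, and $z_t$ is preceded and followed by slow arcs of length $\ell$, then
$$\Big|\frac{d}{du}\xi(z_u)\Big|\ge\frac12|\dot z_u|$$
on the arcs of length $\rho$ before and after $z_t$. At a passage, $[\dot z_t]\in\ker A_\sigma$.
\item If $t,t'$ are passages of $z,z'$ through $\sigma$ and $\xi(z_t)=\xi(z'_{t'})$, then $z'_{t'}\approx z_t$.
\item If $t$ is a passage of $x$ through $\sigma$, there is $s$ such that $y_{t+s}\approx x_t$ and the arc of $x$ between the times $t$ and $t+s$ converges to $\sigma$. These two properties determine $s$ up to $o(1)$.
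\end{enumerate}
\end{lemma}

We call the arc in (1) \emph{straight}, and the number $s$ in (3) the \emph{lag} at $t$. The lag need not be bounded.

\begin{proof}
(1) By Lemma~\ref{l.land} and its reversed form, a limit direction $[\dot z_u]$ on these arcs has no stable and no unstable component. So it spans the center of a singularity within $2\rho$ of $\sigma$. For small $\rho$, this line is close to $\ker A_\sigma$.

(2) Suppose that $w=z'_{t'}-z_t$ is non-zero. Then $[w]$ lies in the sum of the stable and unstable spaces, where $A_\sigma$ is invertible. Projecting~\eqref{e.field} to this sum and using (1), we get $|w|=o(|\dot z_t|+|\dot z'_{t'}|)$. Hence $|w|=o(|\dot z_t|)$.

(3) We have $\xi(y_u)=\xi(x_u)+O(\vep)$. By (1), there is a time $t+s$ on the straight arc with $\xi(y_{t+s})=\xi(x_t)$, and the arc of $x$ between $t$ and $t+s$ has length $O(\vep)$. The function $\xi(y_u)$ varies by an amount bounded below on each side of $t+s$. So $t+s$ is a passage of $y$, and (2) applies.

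If $s'$ has the same two properties, the arc of $y$ between $t+s$ and $t+s'$ converges to $\sigma$, so it is part of a straight arc. Its length is then at most $2|\xi(y_{t+s})-\xi(y_{t+s'})|=o(|\dot y_{t+s}|)$. Speeds change by a bounded factor in unit time, so $s'-s\to0$.
\end{proof}

\begin{lemma}\label{l.count}
Let $t_0\le t_1$ and $h\ge0$. Suppose that $x_{[t_0,t_1+h]}$ is slow, that $t_0$ is a passage through $\sigma$, and that $t_1+h$ is a passage through some singularity. If
$$\sup_{t\in[t_0,t_1]}|x_{t+h}-x_t|\to0\quad\text{and}\quad\diam x_{[t_1,t_1+h]}\to0,$$
then $x_{[t_0,t_0+h]}$ converges to $\sigma$.
\end{lemma}

\begin{proof}
Fix a small closed ball $B$ around $\sigma$ on which~\eqref{e.xi} holds, and then a much smaller $\rho'>0$. Let $\varphi$ equal $0$ on $(-\infty,-\rho']$, equal $1$ on $[\rho',\infty)$, and be affine in between. Define $\zeta:M\to\RR/\ZZ$ by $\zeta=\varphi\circ\xi$ on $B$ and $\zeta=0$ elsewhere. By~\eqref{e.xi}, $\zeta$ is continuous on a neighborhood of $\Sing(X)$. Let $g(u)$ be a continuous real lift of $\zeta(x_u)$ on $[t_0,t_1+h]$.

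The function $g$ is monotone. Indeed, by Lemma~\ref{l.pass}(1), every point of our arc in $B\cap\{|\xi|\le\rho'\}$ lies on a straight arc that crosses $\{\xi=0\}$. By Lemma~\ref{l.pass}(2), all these crossings have the same direction.

The continuous function $g(t+h)-g(t)$ is within $o(1)$ of $\ZZ$ on $[t_0,t_1]$, and it is $o(1)$ at $t_1$. So it is $o(1)$ at $t_0$. By monotonicity, $\zeta(x_u)\to1/2$ uniformly on $[t_0,t_0+h]$. By~\eqref{e.xi}, this means that $x_u\to\sigma$.
\end{proof}

\subsection{Cutting the singular set}
We call a compact set $K\subset\Sing(X)$ \emph{tame} if it has a spectral splitting
$$T_KM=S\oplus C\oplus U,\qquad\dim C\le2,$$
into bundles of constant dimensions, with the following property. At each point, the real parts strictly increase from each bundle to the next, and they are negative on $S$ and positive on $U$. Trivial bundles are allowed. Such a splitting extends to all singularities close to $K$.

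\begin{lemma}\label{l.doors}
There is a finite set $\Delta$ of singularities with one-dimensional center such that the following holds for all small $\ell>0$. If $K_0\subset\Sing(X)$ is a point, or a compact connected set disjoint from $\Delta$, then the singularities within distance $3\ell$ of $K_0$ form a tame set.
\end{lemma}

\begin{proof}
The set $\Sing(X)$ is the union of the following compact sets $Z$: the non-empty sets $\{\chi_{k+1}=\chi_{k+2}=0\}$, and the single points with center of dimension at most one. By the hypothesis on $X$, each $Z$ is tame, with $C$ equal to the center. Choose $\delta_Z>0$ so that its splitting extends to the singularities within $2\delta_Z$ of $Z$. Those among them that are not in $Z$ have center of dimension at most one, so $DX$ has rank at least $d-1$ there.

By the implicit function theorem, the singularities whose distance to $Z$ lies in $[\delta_Z/2,\delta_Z]$ are contained in finitely many compact $C^1$ arcs. On such an arc, almost every level set of a Lipschitz function is finite. Also, hyperbolic singularities are isolated, hence countable. So $Z$ has an open metric neighborhood $V_Z$, of radius less than $\delta_Z$, whose boundary contains only finitely many singularities, all with one-dimensional center.

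Cover $\Sing(X)$ by finitely many of the $V_Z$, and let $\Delta$ be the set of singularities on their boundaries. Every $K_0$ as in the statement lies in one of these $V_Z$. It suffices to take $3\ell\le\min\delta_Z$.
\end{proof}

\subsection{Gates}
Fix $\Delta$ and $\ell$ as above, with $\ell$ so small that~\eqref{e.xi} holds within distance $\ell$ of each $\sigma\in\Delta$. Put $c=\sqrt\vep$. The set $\cG$ of \emph{gates} consists of:
\begin{itemize}
\item the \emph{fast points}, where $|Y|\ge c$;
\item the \emph{doors}: points $z$ with $|z-\sigma|<\ell$ and $\xi_\sigma(z)=0$ for some $\sigma\in\Delta$, which are preceded and followed by orbit arcs of length $\ell$ on which $|Y|<c$.
\end{itemize}
This Borel set depends on $Y$ and $\vep$, but not on $x$ or $y$. We call $t$ a gate time, a fast time or a door time if $x_t$ is a point of that kind.

At a fast time we have $y_t\approx x_t$, and we put $s(t)=0$. By~\eqref{e.xi}, a door time is a passage through a point of $\Delta$, and we let $s(t)$ be a lag as constructed in Lemma~\ref{l.pass}(3). In both cases we define
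$$r(t)=r(x_t,y_{t+s(t)}).$$

For small $\rho$, the straight arc around a door contains no other gate. So the gate times form a closed set. Moreover, if $t$ is a door time and $t'\ne t$ is a gate time, then $|t'-t|\to\infty$, and the diameter of the arc of $x$ between them is bounded below.

Suppose that $(a,b)$ contains no gate time. We enlarge $[a,b]$ to $I=[a^-,b^+]$ by adding an arc of length $\ell$ at each end that is a door time. The interval $I$ is slow.

\begin{lemma}\label{l.tame}
The set $K=\lim x_I$ is tame.
\end{lemma}

\begin{proof}
If $x_I$ has length at most $6\ell$, apply Lemma~\ref{l.doors} to the limit of its midpoint. Otherwise remove an arc of length $3\ell$ at each end, and let $K_0$ be the limit of what remains. It suffices to show that $K_0\cap\Delta=\emptyset$. If a remaining point $x_t$ converges to $\sigma\in\Delta$, then $t$ is a passage, and $\xi_\sigma$ vanishes at a point at distance $o(1)$ from $x_t$ along the orbit. That point is a door in $x_{(a,b)}$, a contradiction.
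\end{proof}

\section{The slope at consecutive gates}\label{s.6}

\begin{proposition}\label{p.gates}
Suppose that $b-a\to\infty$ and that $(a,b)$ contains no gate time. Assume that either $a$ and $b$ are gate times, or $y_a\approx x_a$ and $y_b\approx x_b$; in the latter case put $s(a)=s(b)=0$. If $r(a)$ is bounded below, then $r(b)\to\infty$.
\end{proposition}

The proof takes up this section. We assume that $r(a)$ is bounded below and $r(b)$ is bounded, and look for a contradiction.

Let $I$, $K$ and $S\oplus C\oplus U$ be given by Lemma~\ref{l.tame}. Reversing time preserves our assumption, replaces $i$ by $d-1-i$, and exchanges $S$ and $U$. If $i>\dim S$, then $d-1-i\le\dim U$, because $\dim C\le2$. So we may assume that $i\le\dim S$, and then $\chi_i<0$ on $K$. If $s(a)=s(b)=0$, Proposition~\ref{p.nolag} gives the contradiction.

\begin{remark}
If the singularities of $X$ are isolated, one can take $\Delta=\emptyset$, and the proof ends here.
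\end{remark}

From now on, $a$ and $b$ are gate times, and at least one of them is a door time. Then $\diam x_{[a,b]}$ is bounded below. So $K$ is a non-trivial continuum, and $A_\sigma$ has the eigenvalue $0$ at every $\sigma\in K$.

\subsection{Carrying the lag backwards}
Let $t'$ be the first time in $I$ at which $|\dot x^S|\le|\dot x^{C\oplus U}|$. It exists because $I$ contains a passage. By Lemma~\ref{l.land}, the length of $x_{[a^-,t']}$ tends to zero. By Lemma~\ref{l.cone}, $[\dot x_t]\notin S$ for $t\ge t'$. So every point of $K$ is a limit of points $x_t$ with $\chi^+([\dot x_t])>\chi_i$, and Lemma~\ref{l.match}(1) gives $\chi_i<\chi_{i+1}$ on $K$. Put $P=P_i$ and $Q=Q_i$.

By Lemma~\ref{l.land} we have $[\dot x_b]\in Q$, so $\hat F=Q$ at time $b$. Choose $s=s(b)+o(1)$ so that $y_{b+s}-x_b$ is the normal displacement. Since $r(b)$ is bounded,
$$[y_{b+s}-x_b]\notin Q .$$

Suppose first that $s\to0$. If $a$ is a door time, then $[\dot x_a]$ and $[\dot y_{a+s}]$ lie in $\ker A\subset Q$. Lemma~\ref{l.rigid} then gives $y_{a+s}\approx x_a$, so $s(a)\to0$. If $a$ is fast, then $s(a)=0$. In both cases Proposition~\ref{p.nolag} gives a contradiction.

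So we may assume that \emph{$h=|s|$ is bounded below}. In particular, $b$ is a door time. Let $(\bar x,\bar y)=(x,y)$ if $s>0$, and $(\bar x,\bar y)=(y,x)$ if $s<0$. Put $\bar b=\min(b,b+s)$. The arc $x_{[\bar b,\bar b+h]}$ converges to a point, so $a<\bar b$ and $\bar b+h\in I$. By Lemma~\ref{l.rigid}, the difference $w_t=\bar y_{t+h}-\bar x_t$ is a chord on $[a^-,\bar b]$, and on this interval
\begin{equation}\label{e.w}
|w_t|\lesssim|(\dot{\bar y}_{t+h}-\dot{\bar x}_t)^P|,\qquad |x_{t+h}-x_t|\le\vep+|w_t|\to0 .
\end{equation}

\begin{lemma}\label{l.lag}
Let $t_0\in[a,\bar b]$ be a passage of $x$ through some $\sigma$, and suppose that the length of $x_{[a^-,t_0]}$ is bounded below. Then $t_0-h\ge a^-$, the arc $x_{[t_0-h,t_0+h]}$ converges to $\sigma$, and the lag at $t_0$ is $s+o(1)$.
\end{lemma}

\begin{proof}
Lemma~\ref{l.count}, with $t_1=\bar b$, shows that $x_{[t_0,t_0+h]}$ converges to $\sigma$. Choose $t\in[a^-,t_0)$ on the straight arc with $x_t\not\to\sigma$. By~\eqref{e.w}, $x_{t+h}\not\to\sigma$, so $t+h<t_0$. Hence $t_0-h\ge a^-$, and~\eqref{e.w} shows that $x_{[t_0-h,t_0]}$ also converges to $\sigma$.

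Now $t_0+s$ is a passage of $y$. Both $[\dot x_{t_0}]$ and $[\dot y_{t_0+s}]$ lie in $\ker A_\sigma\subset Q$, so~\eqref{e.w} gives $y_{t_0+s}\approx x_{t_0}$. We conclude by Lemma~\ref{l.pass}(3).
\end{proof}

If $a$ is a door time, we apply this lemma with $t_0=a$. It shows that $s(a)=s+o(1)$, and that $y_{t+s}-x_t$ is a chord on $[a,b]$. This contradicts Proposition~\ref{p.nolag} with $z=y_s$.

It remains to treat the case where \emph{$a$ is a fast time}. Then $a^-=a$ and $|\dot x_a|=c$. We put $\sigma=\lim x_a$ and $p_a=[\dot x_a]=[\dot y_a]$, and distinguish two cases.

\subsection{The case $p_a\in P$}
By Lemma~\ref{l.match}(2), there is a splitting $T_\sigma M=P\oplus L\oplus Q'$, where $Q'=Q_{i+1}$ and $L$ is an eigenline with eigenvalue $\chi=\chi_{i+1}(\sigma)$. Also, $\hat E=P\oplus L$ at time $a$. Since $0$ is an eigenvalue and $\chi_i<0$, we have $\chi\le0$.

Choose $s'\to0$ so that the chord $v_t=y_{t+s'}-x_t$ equals the normal displacement at $t=a$. Since $r(a)$ is bounded below, $[v_a]\notin P\oplus L$.

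\emph{Suppose that $\chi=0$.} Then $L$ is the center of $\sigma$, and $Q'$ is its unstable space. Let $t_0$ be the first time after $a$ at which $x$ reaches a small fixed distance from $\sigma$. This is a passage of both $x$ and $y$, and $t_0<\bar b$. The reversed form of Lemma~\ref{l.rigid}, applied on $[a,t_0]$ to the splitting $P_{i+1}\oplus Q_{i+1}$, gives $y_{t_0+s'}\approx x_{t_0}$. So the lag at $t_0$ is $o(1)$. By Lemma~\ref{l.lag}, $h\to0$, a contradiction.

\emph{Suppose that $\chi<0$.} Let $t$ be the first time in $[a,\bar b]$ at which both $\dot{\bar x}_t$ and $\dot{\bar y}_{t+h}$ satisfy $|(\cdot)^P|\le|(\cdot)^Q|$. At time $a$ the first of these vectors has its limit direction in $P$, and at time $\bar b$ both have their limit directions in $Q$. So $t$ exists, equality holds for one of the two vectors, and $t-a\to\infty$ and $\bar b-t\to\infty$.

Lemma~\ref{l.land}, applied to the vector for which equality holds, shows that $x_{[a,t]}$ converges to $\sigma$. Lemma~\ref{l.cone} then gives
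$$[v_t]\in Q',\qquad[w_t]\in P .$$

Let $m=\max(|\dot{\bar x}_t|,|\dot{\bar y}_{t+h}|)$, $p=\lim\dot{\bar x}_t/m$ and $p'=\lim\dot{\bar y}_{t+h}/m$. By~\eqref{e.w}, $|w_t|=O(m)$, so~\eqref{e.field} gives $p'-p\in P$. Thus $p$ and $p'$ have the same component in $Q$, and it is non-zero by the choice of $t$. One of the two, say $q$, also has a non-zero component in $P$. Both parts of Lemma~\ref{l.match} apply to $q$, and they give
$$T_\sigma M=\hat E+\hat F=P+\RR q+Q'.$$
Hence the common $L$-component $p^L$ of $p$ and $p'$ is non-zero.

By Lemma~\ref{l.land}, $\bar y_{[a,t+h]}$ converges to $\sigma$. Put $m'=|\dot{\bar y}_t|$. Lemma~\ref{l.cone}, for the splitting $(P\oplus L)\oplus Q'$, gives
$$[\dot{\bar y}_t]\notin Q',\qquad|\dot{\bar y}_{t+u}|\lesssim e^{-\lambda u}m'\quad\text{for }0\le u\le h .$$
In particular $m\lesssim e^{-\lambda h}m'$, and $\bar y_{[t,t+h]}$ has length $O(m')$. Together with $|w_t|=O(m)$, this yields $|v_t|=O(m')$. Since $[v_t]\in Q'$ and $s'\to0$, formula~\eqref{e.field} shows that
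$$(\dot{\bar y}_t-\dot{\bar x}_t)^{P\oplus L}=o(m').$$
As $[\dot{\bar y}_t]\notin Q'$, this forces $m'=O(m)$. So $h$ is bounded, with a limit $h_\infty>0$. The $L$-component of the last display now reads $e^{-\chi h_\infty}p^L=p^L$, a contradiction.

\subsection{The case $p_a\notin P$}
Here we show that the orbit of $x$ spirals on a surface, and that the spiral traps it.

\emph{Step 1: choice of times.} Choose $a'$ with $a'-a\to\infty$ so slowly that $\vep=o(|\dot x_{a'}|)$ and $x_{[a,a']}$ converges to $\sigma$. By Lemma~\ref{l.cone}, $[\dot x_t]$ and $[\dot y_t]$ lie in $Q$ for $t\in[a',b^+]$. So~\eqref{e.w} gives
\begin{equation}\label{e.per}
|x_{t+h}-x_t|\le2\vep+o(|\dot x_t|)\qquad\text{on }[a',\bar b].
\end{equation}

In the limit of the straight arc that precedes $x_b$, choose a singularity $\sigma'$ different from $\sigma$ and from $\lim x_b$. Its center is one-dimensional. Let $b_2$ be the first time after $a'$ at which $x$ meets $\{\xi_{\sigma'}=0\}$ in a small fixed closed ball around $\sigma'$. Then $b_2<\bar b$, and $b_2$ is a passage through $\sigma'$. Choose $b_1<b_2$ so that $x_{[b_1,b_2]}$ has a small fixed length.

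Lemma~\ref{l.lag} applies to every $t\in[b_1,b_2]$. Thus $x_{[t,t+h]}$ converges to a point and is part of a straight arc, so its length is $O(|x_{t+h}-x_t|)$. In particular $b_1+h<b_2$. Moreover,
\begin{equation}\label{e.far}
\text{the distance from $x_{b_2}$ to $x_{[a',b_1+h]}$ is bounded below.}
\end{equation}
Otherwise there would be an earlier passage through $\sigma'$, and hence an earlier zero of $\xi_{\sigma'}$ in the ball.

Let $m$ be the maximum of $|\dot x_t|$ on $[a',b_2]$, attained at $t_0$. Then $\vep=o(m)$, and~\eqref{e.per} becomes
\begin{equation}\label{e.om}
|x_{t+h}-x_t|=o(m)\qquad\text{on }[a',b_2].
\end{equation}
For $t\in[b_1,b_2]$, the arc $x_{[t,t+h]}$ therefore has length $o(m)$. As $h$ is bounded below, the speed is $o(m)$ on $[b_1,b_2]$. Let $t_1$ be the last time in $[a',b_2]$ at which the speed is at least $m/2$. We have $x_{t_1+h}\approx x_{t_1}$, so
$$t_0<t_1<t_1+h<b_1 .$$

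\emph{Step 2: $[\dot x_t]\in C$ for $t\in[t_0,b_2]$.} The component in $U$ vanishes, by the reversed form of Lemma~\ref{l.land}. For the component in $S$, it suffices by Lemma~\ref{l.cone}(1) to consider $p=[\dot x_{t_0}]$. By~\eqref{e.om}, $\dot x_{t_0+h}=\dot x_{t_0}+o(m)$. If $p^S\ne0$, Lemma~\ref{l.cone}(2) shows that $h$ is bounded. Then $e^{h_\infty A}p=p$ with $h_\infty>0$, which is impossible when $p^S\ne0$.

\emph{Step 3: if $t_1\le t<t'\le b_2$ and $x_{t'}-x_t\to0$, then $[x_{t'}-x_t]\in C$.} This difference is non-zero, since otherwise the orbit would be periodic and $(a,b)$ would contain a fast time. Put $k=t'-t$. If $k\to0$, the claim follows from Step~2. So let $k$ be bounded below, and put $\eta_u=x_{u+k}-x_u$.

Suppose that $[\eta_t]\notin S\oplus C$. Step~2 and the reversed form of Lemma~\ref{l.rigid}, applied on $[t,b_2-k]$, give $x_{b_2-k}\approx x_{b_2}$. Then $x$ meets $\{\xi_{\sigma'}=0\}$ near $\sigma'$ at a time $b_2-k+o(1)$. This contradicts the choice of $b_2$.

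Suppose that $[\eta_t]\notin C\oplus U$. Step~2 and Lemma~\ref{l.rigid}, applied on $[t_0,t]$, give $|\eta_{t_0}|=o(m)$. By Lemma~\ref{l.cone}(2), $|\eta_u|\le e^{-\lambda(u-t_0)}o(m)$ on this interval. Summing over those $u=t_0,t_0+k,t_0+2k,\dots$ that do not exceed $t$, we find $u^*\in(t,t']$ with $x_{u^*}\approx x_{t_0}$. The speed at $u^*$ is $m-o(m)$, which contradicts the choice of $t_1$.

\emph{Step 4: projection to a surface.} Let $C'$ be a smooth subbundle of $TM$, defined near $K$ and close to $C$ on $K$. The section of $TM/C'$ induced by $X$ vanishes on $K$. Its derivative there is $A$ modulo $C'$, which is surjective and has kernel close to $C$. So near $K$, the set $W=\{z:X(z)\in C'_z\}$ is a $C^1$ submanifold of dimension $\dim C$ containing $K$.

Take a tubular neighborhood of $W$ whose fibers have directions close to $S\oplus U$. It gives a $C^1$ retraction $\Pi$ onto $W$, with $D\Pi$ injective on $C$ at the points of $K$. If $\dim C=1$, replace $W$ by $W\times\RR$. In either case $W$ is now a surface, which we may take connected. We fix a Riemannian metric on it.

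Let $\gamma(t)=\Pi(x_t)$ for $t\in[t_1,b_2]$. The map $\Pi$ is injective on $K$, so Steps~2 and~3 imply
\begin{equation}\label{e.bilip}
|x_t-x_{t'}|\lesssim d(\gamma(t),\gamma(t')),\qquad|\dot x_t|\lesssim|\dot\gamma(t)|\lesssim|\dot x_t|.
\end{equation}
In particular, $\gamma$ is a simple arc. We lift $\gamma$ to the universal cover of $W$, which we identify topologically with an open subset of the sphere $\mathbb S^2$. The estimates~\eqref{e.bilip} remain true for the lift.

In the cover, $d(\gamma(t+h),\gamma(t))=o(m)$ at $t=b_1$, because $\gamma|[b_1,b_1+h]$ has length $o(m)$. By~\eqref{e.om} and continuity, the same holds for all $t\in[t_1,b_1]$. Close each arc $\gamma|[t,t+h]$ by the short geodesic to form a loop $\Gamma_t$. These loops give a homotopy from $\Gamma_{t_1}$ to a loop of length $o(m)$. Let $V$ be the $\delta m$-neighborhood of $\gamma([t_1,b_1+h])$, where $\delta\to0$ sufficiently slowly. Then
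\begin{equation}\label{e.null}
\Gamma_{t_1}\text{ is contractible in }V.
\end{equation}
By~\eqref{e.far} and~\eqref{e.bilip}, the point $q_+=\gamma(b_2)$ is not in $V$.

\emph{Step 5: the Poincar\'e--Bendixson argument.} We work in a lift of a fixed chart of $W$, around $\gamma(t_1)$. Fix a small $\kappa>0$. By~\eqref{e.bilip} and the Lipschitz continuity of $Y$, we have $|\dot\gamma(t)-\dot\gamma(t_1)|\le|\dot\gamma(t_1)|/10$ whenever $\gamma(t)$ is within $3\kappa m$ of $\gamma(t_1)$.

Let $\Sigma$ be the segment of length $4\kappa m$ centered at $\gamma(t_1)$ and orthogonal to $\dot\gamma(t_1)$. The arc $\gamma$ crosses $\Sigma$ transversely, always in the same direction, at times $t_1=u_0<u_1<\cdots$. Since $\gamma(t_1+h)$ is within $o(m)$ of $\gamma(t_1)$, there is $l\ge1$ with $u_l=t_1+h+o(1)$.

Let $J_j$ be the Jordan curve made of $\gamma|[u_{j-1},u_j]$ and the piece of $\Sigma$ joining its ends. Since $\gamma$ is simple and crosses $\Sigma$ in only one direction, $J_j$ separates the part of $\Sigma$ beyond $\gamma(u_{j-1})$ from $\gamma((u_j,b_2])$. As in the proof of the Poincar\'e--Bendixson theorem, the points $\gamma(u_j)$ therefore move monotonically along $\Sigma$.

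Let $q_-\in\Sigma$ be the point at distance $\kappa m$ from $\gamma(u_0)$, on the side with no crossing. Then $q_-\notin V$, since a point of $\gamma$ within $o(m)$ of $q_-$ would give a crossing on that side. Every $J_j$ separates $q_-$ from $q_+$. Moreover, $q_-$ lies to the left of all the $J_j$ or to the right of all of them. So they all represent the same generator of
$$H_1(\mathbb S^2\setminus\{q_-,q_+\})=\ZZ .$$
The loop $\Gamma_{t_1}$ is homologous in $V$ to $J_1+\dots+J_l$, so its class in this group is $\pm l\ne0$. This contradicts~\eqref{e.null}, and completes the proof of Proposition~\ref{p.gates}. \qed

\section{Proofs of the main results}\label{s.7}

\begin{proof}[Proof of Theorem~\ref{m.B}]
Suppose that the theorem fails for some $\tau$. Then there are $Y_n\to X$ that satisfy the hypothesis on measures and are not $(1/n)$-entropy expansive. Two orbits that are $(2/n)$-close at integer times are $\vep_n$-close at all times, where $\vep_n$ is a fixed multiple of $1/n$. Let $\cG$ be the set of gates for $Y_n$ and $\vep_n$, and apply Proposition~\ref{p.pair} with $\kappa=1/n$.

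Along a subsequence the index is constant, and we are in the setting of Section~\ref{s.4}. We have times $a<b$ with
$$y_a\approx x_a,\qquad y_b\approx x_b,\qquad r(x_a,y_a)\to\infty,\qquad r(x_b,y_b)\to0 .$$
By Lemma~\ref{l.nu}, $b-a\to\infty$. If the orbit of $x$ avoids $\cG$, this contradicts Proposition~\ref{p.gates}.

So $a$ and $b$ are gate times. Their lags are $o(1)$ by Lemma~\ref{l.pass}(3), hence $r(a)\to\infty$ and $r(b)\to0$. Put $t_0=a$, and let $t_{k+1}$ be the first gate time in $[t_k+\tau,b]$, as long as there is one. Recall that distinct gate times at bounded distance are both fast, so Lemma~\ref{l.nu} compares their slopes.

We claim that, for large $n$, $r(t_k)\ge1$ for all $k$. If not, choose $k=k_n$ with $r(t_k)\ge1>r(t_{k+1})$. If $t_{k+1}-t_k$ is bounded, Lemma~\ref{l.nu} and domination give $r(t_{k+1})\ge2-o(1)$. If $t_{k+1}-t_k\to\infty$, let $t'\le t_k+\tau$ be the last gate time before $t_{k+1}$. Then $r(t')$ is bounded below, and Proposition~\ref{p.gates} gives $r(t_{k+1})\to\infty$. Both conclusions are absurd, and the claim follows.

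The last $t_k$ is within $\tau$ of $b$. So $r(b)$ is bounded below, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.A}]
Combine Theorem~\ref{m.B} with Lemmas~\ref{l.adapted} and~\ref{l.center}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{m.C}]
Let $f_n$ and $f$ be the time-one maps, and take $\vep$ from Theorem~\ref{m.A}. Choose a finite partition $\sC$ of diameter less than $\vep$ whose boundaries have zero $\mu$-measure. By Bowen's theorem~\cite{B72}, a partition of diameter less than $\vep$ realizes the entropy of every invariant measure of an $\vep$-entropy expansive homeomorphism of $M$. So, for every $k$ and all large $n$,
$$h_{\mu_n}(X_n)\le\frac1kH_{\mu_n}\Big(\bigvee_{j=0}^{k-1}f_n^{-j}\sC\Big)\xrightarrow[n\to\infty]{}\frac1kH_\mu\Big(\bigvee_{j=0}^{k-1}f^{-j}\sC\Big).$$
Letting $k\to\infty$ gives the inequality. The other assertions follow from it by the variational principle and weak* compactness.
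\end{proof}

\begin{proof}[Proof of Corollary~\ref{m.D}]
Star vector fields form an open set. As is well known, this set is disjoint from $\cT$, because a homoclinic tangency can be perturbed to create a non-hyperbolic periodic orbit (see for instance~\cite{LSWW}). So it is disjoint from $\Cl(\cT)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l.adapted}}

We use four known results. None of them makes an assumption on the singularities.
\begin{enumerate}[label=(\alph*)]
\item (Wen~\cite{W02,W04}; for flows see~\cite[Lemma 2.9]{GY} and~\cite[Lemma 4.1]{GYZ}.) If $X\notin\Cl(\cT)$, there are an open neighborhood $\cU_0$ of $X$ and $\tau>0$ with the following property. On a periodic orbit of period at least $\tau$ of a vector field in $\cU_0$, at most one exponent of $\psi_t$ vanishes, counted with multiplicity. If the orbit is a hyperbolic saddle, its stable and unstable bundles form a $\tau$-dominated splitting.
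\item (Ergodic closing lemma~\cite{W96}.) An ergodic measure of $Y$ that gives no weight to $\Sing(Y)$ is a limit of measures carried by periodic orbits of vector fields $Y_k\to Y$.
\item (Franks' lemma for flows~\cite[Appendix]{BGV}.) Small perturbations of $\psi_t$ along a periodic orbit are realized by $C^1$ small perturbations of the vector field that keep the orbit.
\item (Ma\~n\'e~\cite[Section II]{Ma}.) Consider a family of periodic sequences of linear isomorphisms, uniformly bounded together with their inverses. Suppose that, for some $\delta>0$, all their periodic $\delta$-perturbations have only negative exponents. Then there are $m\ge1$, $K>0$ and $\lambda<1$ such that, for each sequence of period $p\ge m$, the product of the norms of the first $\lfloor p/m\rfloor$ blocks of length $m$ is at most $K\lambda^{\lfloor p/m\rfloor}$.
\end{enumerate}

\begin{proof}
Let $\mu$ be an ergodic measure of $Y\in\cU_0$ with positive entropy, and let $\lambda_1\le\dots\le\lambda_{d-1}$ be its exponents for $\psi_t$. By Ruelle's inequality~\cite{Ru}, $\lambda_1<0<\lambda_{d-1}$.

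Let $\cI$ be the set of $j$ for which the orbits $\gamma_k$ in (b) can be chosen hyperbolic, with stable bundle of dimension $j$. By (c), $\cI$ is non-empty. The periods tend to infinity, because $\mu$ has positive entropy. If $j\in\cI$ and $0<j<d-1$, the splittings in (a) converge to a $\tau$-dominated splitting $E\oplus F$ of index $j$ over the regular part of $\supp\mu$. If $j=d-1$, put $E=\cN$.

Suppose that $j\in\cI$ and $\lambda_j>0$. Cut each $\gamma_k$, starting from any of its points, into equal time steps whose length tends to $1$, and restrict $\psi_t$ to the stable bundle. Suppose that (d) applies to these sequences for all large $k$. Averaging over the starting point and letting $k\to\infty$, we get
$$m\lambda_j\le\int\log\|\psi_m|E\|\,d\mu\le\log\lambda<0,$$
which is false. (The integrands are uniformly bounded and converge at regular points, and $\mu(\Sing(Y))=0$.) So, along a subsequence, perturbations of size tending to zero make the largest exponent on the stable bundle non-negative, and hence, by continuity, zero. We realize them by (c), without changing the unstable exponents. By (a), the zero exponent is simple, and one more small perturbation shows that $j-1\in\cI$.

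In the same way, $j\in\cI$ and $\lambda_{j+1}<0$ imply $j+1\in\cI$. After finitely many steps we reach $i\in\cI$ with $1\le i\le d-2$ and $\lambda_i\le0\le\lambda_{i+1}$. Thus $\mu$ is $\tau$-adapted.
\end{proof}

\end{document}
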